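# Universal dynamics for the Smoluchowski coagulation equation with injection

Claude

*Autonomous unpublished manuscript*

**Abstract.** A coagulating system fed by a steady source of monomers is expected to relax to a unique stationary state with a power law tail, provided the kernel satisfies the locality condition. We prove that this fails for open sets of positive homogeneous kernels. There can be a continuum of stationary solutions, none with a power law tail, and the solution starting from the empty state can oscillate forever. Both facts come from a universality theorem: the equation can reproduce any finite-dimensional vector field up to a prescribed error. In the gelling range it can reproduce infinite chains of coupled systems and run any Turing machine.

## 1 Introduction

### 1.1 Motivation and background

We consider the coagulation equation with injection of monomers,

$$\dot f_k=\frac12\sum_{i+j=k}K(i,j)f_if_j-f_k\sum_{j\ge1}K(k,j)f_j+\delta_{k,1},\qquad k\ge1. \tag{1.1}$$

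Here $f_k(t)\geq 0$ is the concentration of clusters of size $k$. The kernel is symmetric, homogeneous of degree $\gamma$, and comparable to

$$K_{\gamma,p}(x,y)=(x+y)^{\gamma+2p}(xy)^{-p},\qquad 0\le\gamma+2p<1. \tag{1.2}$$

The inequality $\gamma+2p<1$ is the *locality condition*. It is necessary and sufficient for the existence of stationary solutions [7]; see also [12].

A stationary solution carries the same mass flux through every size, and dimensional analysis suggests that $f_k\sim Ak^{-(\gamma+3)/2}$. The usual picture, modelled on Kolmogorov's theory of turbulence, has three parts: the stationary solution is unique, it has this tail, and it attracts the time-dependent solutions. The constant kernel can be treated by Laplace transform [5, 10]. For general kernels, uniqueness is stated as an open problem in [8].

The work closest to ours is that of Ferreira, Lukkarinen, Nota and Velázquez [9]. By bifurcation, they found curves of kernels for which small log-periodic modulations of the power law also carry a constant flux on $(0,\infty)$. This leaves undecided whether a source ever produces a tail other than the power law, and it does not address uniqueness or relaxation for (1.1). Oscillations in time have been found when a further mechanism is present, such as atomization [16], depletion [14], or a cutoff combined with a nonlocal kernel [1].

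We show that all three parts of the picture can fail for (1.1) itself, and that the failure persists when the kernel is perturbed.

### 1.2 Main results

Let $\mathcal K_{\gamma,p}$ be the class of kernels $\Psi(x/(x+y))K_{\gamma,p}(x,y)$, where $\Psi\in C[0,1]$ is positive and $\Psi(s)=\Psi(1-s)$. This is the class studied in [9]. We give it the topology of uniform convergence of $\Psi$, so that smooth kernels are dense.

A *stationary solution* is required to satisfy $\sum k^{\gamma+p}f_k<\infty$. For the time-dependent problem we assume $\gamma+p<1$, which follows from (1.2) if $\gamma\le1$. A *solution* is then a sequence of nonnegative continuous functions that satisfies (1.1) in integrated form, with $\sum kf_k(t)$ locally bounded. Solutions exist by the usual truncation argument. Our statements apply to every solution, so their uniqueness is not needed.

Put $s_i=2^{i+4}+1$. Let $\mathcal N=\{0,1,2,\dots\}$ if $\gamma>1$, and $\mathcal N=\{0\}$ if $\gamma\le1$.

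**Theorem 1.1 (universality).** *Assume (1.2) and $\gamma+p<1$. Let $\eta>0$, and let $F:([0,1]^m)^3\to[0,1]^m$ be continuous, extended to $\mathbb R^{3m}$ by projecting onto the cube. If $\gamma\le1$, let $F$ depend only on its middle argument.*

*There are a nonempty open set $\mathcal U\subset\mathcal K_{\gamma,p}$ and numbers $\varepsilon,\lambda,r,t_*>0$ with the following property. For every $K\in\mathcal U$ and every solution with $f(0)=0$, there are locally Lipschitz functions $\ell_n,\rho_n>0$ and $x_n\in\mathbb R^m$ of $t\ge t_*$, for $n\in\mathcal N$, such that:*

*(a) $\ell_0=\rho_0=1$. The ratios $\ell_{n+1}/\ell_n$ and $\rho_{n+1}/\rho_n$ are within $\eta$ of $2$ and $2^{-(\gamma+1)/2}$. The rates $\omega_n=\lambda\rho_n\ell_n^\gamma$ satisfy $\omega_n\le\omega_{n+1}\le2\omega_n$.*

*(b) The positive part $x_{n,i}^+$ is within $\eta$ of*
$$\frac1{\varepsilon\rho_n}\sum_{|\log(k/(s_i\ell_n))|\le r}f_k .$$
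*For $n=0$ this quantity is $f_{s_i}/\varepsilon$.*

*(c) With $x_{-1}=0$, we have $|x_0(t_*)|\le\eta$ and, almost everywhere,*
$$\big|\omega_n^{-1}\dot x_n+x_n-F(x_{n-1},x_n,x_{n+1})\big|\le\eta .$$

On a smaller cube, every continuous vector field has a positive multiple of the form $F(x)-x$. The same construction gives the following three results.

**Theorem 1.2 (stationary solutions).** *For all $\gamma,p$ satisfying (1.2) there is a nonempty open subset of $\mathcal K_{\gamma,p}$ on which (1.1) has a continuum of stationary solutions. For no stationary solution does $k^{(\gamma+3)/2}f_k$ have a finite positive limit.*

**Theorem 1.3 (no relaxation).** *Assume (1.2) and $\gamma+p<1$. There is a nonempty open subset of $\mathcal K_{\gamma,p}$ on which every solution with $f(0)=0$ satisfies*
$$\limsup_{t\to\infty}f_{33}(t)>3\liminf_{t\to\infty}f_{33}(t)>0 .$$

**Theorem 1.4 (computation).** *Assume (1.2), $\gamma>1$ and $\gamma+p<1$. Let $(\sigma_l)$ be any computable sequence in $\{33,65,129\}$ with $\sigma_{l+1}\ne\sigma_l$. There are $\varepsilon>0$ and a nonempty open subset of $\mathcal K_{\gamma,p}$ on which every solution with $f(0)=0$ displays this sequence. That is, there are times $t_1<t_2<\dots\to\infty$ such that, for $k\in\{33,65,129\}$,*
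$$\max_{[t_l,t_{l+1}]}f_k>\varepsilon/2\iff k=\sigma_l .$$

If $(\sigma_l)$ encodes an enumeration of the halting programs, we obtain a fixed smooth kernel for which no algorithm decides whether a given finite word is ever displayed.

**Remark 1.5.** The kernels are designed, and the concentrations that carry the prescribed dynamics are small. We make no claim about particular physical kernels. The theorems show that positivity, smoothness, homogeneity and locality do not suffice for the usual picture, even generically.

### 1.3 Structure of the paper and notation

Section 2 reduces the theorems to a statement about inhibitory networks. Section 3 proves that statement.

Several ideas come from elsewhere. Tao [17] built circuits that repeat across scales into a quadratic equation, and Turing completeness of fluid flows is studied in [4]. Norris [15] used the suppression of small clusters by large ones, with a non-homogeneous kernel. Concentration in dyadic peaks appears in [2], and our moment bounds adapt [6]. Chemical computation of positive parts by annihilation is known (see [18]), as is the approximation of vector fields by recurrent networks [11]. The protocol in Section 2.5 follows the theory of asynchronous circuits [13].

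Vectors carry the maximum norm unless stated otherwise. We write $a=(\gamma-1)/2$ and $\Delta\varphi(x,y)=\varphi(x+y)-\varphi(x)-\varphi(y)$.

## 2 Proof of the main results

### 2.1 Reformulation in terms of networks

A *network* has finitely many nodes $j=1,2,\dots$, with parameters $S_j,\mu_j>0$, and finitely many edges $e=1,2,\dots$. Each edge has a source $i(e)$, a target $j(e)$, a weight $G_e>0$ and a shift $\nu(e)\in\{-1,0,1\}$. If $\gamma\le1$, all shifts are zero.

**Theorem 2.1.** *Assume (1.2) and $\gamma+p<1$, and fix a network and $\eta>0$.*

*(i) The conclusion of Theorem 1.1 holds for functions $z_n=(z_{n,j})_j$ in place of $x_n$, with (c) replaced by $z_{-1}=0$, $|z_0(t_*)|\le\eta$ and*

$$\Big|\frac{\dot z_{n,j}}{\omega_n}-\mu_j\Big(S_j-\sum_{j(e)=j}G_e\,z^+_{n+\nu(e),i(e)}-z_{n,j}\Big)\Big|\le\eta,\qquad -B\le z_{n,j}\le2S_j. \tag{2.1}$$

*The constant $B$ does not depend on $\eta$ or on the $\mu_j$.*

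*(ii) Let $\gamma>1$. Each $K\in\mathcal U$ is the sum of a kernel in $\mathcal K_{\gamma,p}$ and nonnegative kernels $P_j$ with the following property. Multiply $P_j(x,y)$ by $\vartheta_j\in[0,1]$ in the region $x+y>Y$. Then every stationary solution for the modified kernel satisfies (2.1) with $\dot z=0$, and with $S_j$ in the first inequality replaced by $\vartheta_{n,j}S_j$, where $\vartheta_{n,j}\in[\vartheta_j,1]$.*

*Here $\vartheta_{n,j}=\vartheta_j$ for all large $n$, and $\vartheta_{n,j}=1$ if $3^{n+1}s_j\le Y$. Each $z_n$ is a continuous function of $f$ in the product topology, independent of $Y$ and the $\vartheta_j$. Finally, $k^{(\gamma+3)/2}f_k$ has no finite positive limit.*

### 2.2 Approximation of arbitrary dynamics

*Proof of Theorem 1.1.* Consider the constants and the functions $h(X)=(S-W\cdot X)^+$, with $S>0$ and $W\in[0,\infty)^{3m}$. Their span is dense in $C([0,2]^{3m})$. Indeed, its closure contains all the functions $\exp(W\cdot X)$, to which the Stone–Weierstrass theorem applies. Approximate each $1-F_j$ by an affine combination of finitely many such functions $h_l=(S_l-W_l\cdot X)^+$. If $\gamma\le1$, use only the middle variables.

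The nodes $1,\dots,m$ will carry $x_n$, and have $S_j=\mu_j=1$. Put $X=(x_{n-1}^+,x_n^+,x_{n+1}^+)\in[0,2]^{3m}$. Add three layers of nodes with a common large rate $\mu$, whose inputs $S-\sum Gz^+$ are as follows.

1. The first layer has inputs $S_l-W_l\cdot X$, so its outputs approximate $h_l$.
2. The second has inputs $S_l-h_l\ge0$.
3. The third has as inputs the approximations of $1-F_j$.

The third layer is admissible because both $h_l$ and $S_l-h_l$ may be subtracted, and subtracting both allows its parameter $S$ to be made positive. Finally, join the $j$-th node of the third layer to node $j$ with weight 1.

Apply Theorem 2.1 with a tolerance $\eta'$. In the time $\int\omega_n\,dt$, the vector $X$ is Lipschitz uniformly in $\mu$. Duhamel's formula, applied to each layer in turn, shows that after time $3\mu^{-1/2}$ each fast variable is within $O(\mu^{-1})$ of its ideal value. Hence (c) holds if the approximation is accurate, $\mu$ is large, $\eta'$ is small, and $t_*$ is increased by $3\mu^{-1/2}/\lambda$. ∎

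In the setting of Theorem 2.1(ii), with $\vartheta_j=1$ for $j>m$, the same argument gives

$$|x_{n,j}-F_j(x_{n-1},x_n,x_{n+1})+1-\vartheta_{n,j}|\le\eta. \tag{2.2}$$

### 2.3 A continuum of stationary solutions

*Proof of Theorem 1.2.* Replacing $K$ by $(xy)^\theta K$ and $f_k$ by $k^{-\theta}f_k$ preserves stationary solutions and the value of $\gamma+2p$. We may therefore assume $\gamma>1$ and $\gamma+p<1$.

Let $\phi:[0,1]\to[0,1]$ be continuous, equal to 0 on $[0,0.1]\cup[0.6,0.7]$ and to 1 on $[0.3,0.4]\cup[0.9,1]$. Take $m=3$, $\eta=0.01$, $x_n=(\xi_n,y_n,y_n')$ and
$$F=\big(\min\{y_n,\max\{1-y_n',\phi(\xi_{n+1})\}\},\,1,\,1\big).$$
Modify the kernel with $\vartheta_2=\vartheta$ and $\vartheta_3=1-\vartheta$. By (2.2) and downward induction on $n$, we have $\xi_n\le2\eta$ for all $n$ if $\vartheta=0$, and $\xi_n\ge1-2\eta$ for all $n$ if $\vartheta=1$. Given $N$, for $Y$ large and all $\vartheta$ we also have

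$$|\xi_n-\phi(\xi_{n+1})|\le3\eta,\qquad n\le N. \tag{2.3}$$

Restrict (1.1) to sizes at most $M$, discarding larger products, and call the resulting vector field $V_\vartheta$. For large $C_M$ and small $h$, the map $f\mapsto f+hV_\vartheta(f)$ preserves the simplex $\{f\ge0,\ \sum f_k\le C_M\}$. Browder's theorem [3] states that a continuous family, indexed by $[0,1]$, of self-maps of a compact convex subset of $\mathbb R^M$ has a compact connected set of fixed points meeting both ends of the parameter interval.

The bound in Lemma 3.3(a) below makes the tails of $\sum k^{\gamma+p}f_k$ uniformly small. So we may take a Hausdorff limit as $M\to\infty$. It is a compact connected set of pairs $(f,\vartheta)$, with $f$ stationary, that meets both $\vartheta=0$ and $\vartheta=1$.

Suppose a continuous function on a compact connected set takes values on both sides of a closed interval $I$. Then it maps some compact connected subset onto $I$. Otherwise the preimage of $I$ would split into two disjoint compact sets separating the preimages of the endpoints, and this would disconnect the whole set.

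Choose any sequence of intervals $I_n\in\{[0.1,0.3],[0.7,0.9]\}$. Apply the preceding fact to $\xi_N$ and $I_N$. On the resulting subset, $\xi_{N-1}$ takes values on both sides of $I_{N-1}$, by (2.3). Continuing, we find a stationary solution with $\xi_n\in I_n$ for all $n\le N$.

Letting $N,Y\to\infty$ gives a stationary solution for $K$ itself with $\xi_n\in I_n$ for all $n$. Different sequences give different solutions. The statement about tails is part of Theorem 2.1(ii). ∎

### 2.4 Persistent oscillations

*Proof of Theorem 1.3.* Take $m=2$, let $o=(\frac12,\frac12)$, and let $\mathcal R$ be the rotation by $\pi/4$. Using the Euclidean norm, put
$$F(x)=o+0.4\,\mathcal R(x-o)/\max\{|x-o|,0.1\}.$$
The point $x_0$ starts near 0 and stays within $\eta$ of the unit square. In polar coordinates $(\varrho,\theta)$ about $o$, and in the time $\lambda t$,
$$\varrho'=0.2\sqrt2-\varrho+O(\eta),\qquad \varrho\theta'=0.2\sqrt2+O(\eta).$$
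So $x_0$ circles $o$ forever. The upper and lower limits of $f_{33}/\varepsilon$ are $\frac12\pm0.2\sqrt2+O(\eta)$, and their ratio exceeds 3 for small $\eta$. ∎

### 2.5 Simulation of Turing machines

*Proof of Theorem 1.4.* Take a Turing machine with a one-sided blank tape that moves at every step and never halts. Let it output each $\sigma_l$ by visiting cell 0 in one of three distinguished states while reading a fixed symbol.

A cell state consists of a tape symbol, a flag (*open* or *closed*) and a mode. The mode is *idle*, or else *receiving*, *clearing* or *active* together with a machine state. Let $\square$ be the blank, closed, idle state. There is one more state, $\varnothing$, which counts as idle for the cell above it. The rules are as follows.

1. An idle cell starts receiving $q$ if an active neighbour is instructed to move to it in state $q$.
2. An active cell with a receiving neighbour writes its new symbol and becomes idle.
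3. A receiving cell with idle neighbours becomes active if it is open, and clearing if it is closed.
4. A clearing cell whose upper neighbour is $\square$ becomes open and active.
5. A cell $\varnothing$ above a cell $\varnothing$ becomes blank, closed and clearing, with the initial machine state.

Except in rule 4, cells that are not open ignore their upper neighbour. In addition, the cell above a clearing cell is reset to $\square$.

Initially, cells $-1$ and 0 are $\varnothing$ and all others are unknown. A new cell becomes known when it is reset. Apart from these resets, exactly one known cell can change at each step, whatever the unknown cells contain. The rules therefore run the machine. No rule reverses another.

Encode $\varnothing$ by 0 and the other states by the unit vectors of $\mathbb R^m$, listing the three output states first. Split each transition $\sigma\to\sigma'$ into two flips: set bit $\sigma'$ if bit $\sigma$ is on, then reset bit $\sigma$ if bit $\sigma'$ is on. Rule 5 needs only one flip. Each flip also requires that the other bits of the cell be off, and that the consulted neighbours be exactly in the relevant states. Its condition is thus a conjunction of literals, and only one flip of a known bit is enabled at a time.

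Let $\pi,\theta:\mathbb R\to[0,1]$ be continuous. Let $\pi=0$ below $0.8$ and $\pi=1$ above $0.9$, and let $\theta=0$ below $0.2$ and $\theta=1$ above $0.8$. For a coordinate $u$, give the literals "on" and "off" the values $\pi(u)$ and $\pi(1-u)$, and evaluate conjunctions as products. Let $F^0_\sigma$ be the projection onto $[0,1]$ of
$$\theta(x_{n,\sigma})+\sum(\text{conditions for setting }\sigma)-\sum(\text{conditions for resetting }\sigma).$$
Put $F=(1-\psi)F^0+\psi\,\square$, where $\psi$ is the value of the condition that the lower neighbour is clearing. Apply Theorem 1.1 with $\eta=0.01$.

Say that a coordinate *holds* 0 if it is at most $0.2$, and holds 1 if it is at least $0.8$. Suppose all known coordinates hold the current configuration. Until the bit due to flip holds its new value, every false literal has value zero. Hence every other known coordinate keeps its bit and comes within $0.1$ of it, unless the flip is completed earlier. The enabled condition then has value 1, and the flip is completed in finite time.

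Similarly, suppose the last known cell is clearing. Nothing flips until the next cell holds $\square$, and this occurs in finite time because $\psi$ reaches 1. From then on, that cell is known.

By induction the solution runs the machine. Each flip in cell 0 takes a time bounded below, so the output times tend to infinity. Part (b) of Theorem 1.1 gives the conclusion. ∎

## 3 Construction of the kernel: proof of Theorem 2.1

### 3.1 Definition of the kernel

Fix the network. We choose a large power of two $\Gamma$, then a large multiple of three $L$, and finally a small $\varepsilon$. Put
$$r=2^{7-L},\qquad\lambda=1/\log(1/\varepsilon),\qquad\delta=\lambda^2,\qquad\kappa=\varepsilon^{1/3}.$$
Constants $C,c>0$ may depend on $\gamma$, $p$, the network, $\Gamma$ and $L$. They do not depend on $\varepsilon$, $n$ or the solution. The symbol $o(1)$ refers to $\varepsilon\to0$.

Let $k_j=j+4$ and $\beta_j=1+2^{-k_j}$, so that $s_j=2^{k_j}\beta_j$. For an edge $e$ with data $(i,j,\nu)$, put
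$$\alpha_e=2^{-2L/3}(16\Gamma)^{-e},\qquad \alpha_e'=2^{k_i+\nu-k_j-L}/\alpha_e,$$
$$\zeta_e=1+\alpha'_e\beta_i,\qquad A_e=[1+\alpha_e,\,1+(\Gamma+3)\alpha_e].$$
As $L\to\infty$ we have $r\ll\alpha_e\ll\alpha'_e\ll1$. Let $\Sigma\subset[1,33/32]$ be the union of $\{1\}$, the points $\beta_j$ and $\zeta_e$, and the intervals $A_e$. These components are disjoint, and their mutual distances are much larger than $r$.

For $x\ge y$ let $K_*(x,y)=x^\gamma W(x/y)$, where $W$ is a sum of continuous nonnegative functions. With $J_u=[\mathrm e^{-ur},\mathrm e^{ur}]$, four kinds of summand are bumps.

| Kind | Maximal on | Supported in | Height |
|---|---|---|---|
| doubling | $[1,\mathrm e^{2.8r}]$ | $[1,\mathrm e^{3r}]$ | $1$ |
| production, for each $j$ | $2^{k_j}J_2$ | $2^{k_j}J_3$ | const $\cdot\lambda\varepsilon$ |
| transfer, for $\xi=1/(\alpha_e'\beta_i)$ and $\xi=1/(\alpha_e\zeta_e)$ | $\xi J_2$ | $\xi J_3$ | const $\cdot\lambda$ |
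| capture, for each $e$ | $\frac{2^L}{\beta_j}[1+0.9\alpha_e,1+(\Gamma+1)\alpha_e]$ | $\frac{2^L}{\beta_j}[1+0.8\alpha_e,1+(\Gamma+2)\alpha_e]$ | $\varepsilon^{-1.01}$ |

The last summand, *removal*, is $\lambda$ times a fixed function. It is supported in $2^L[0.66,\mathrm e^{-2r}]$ and positive on $2^L[2/3,\mathrm e^{-2.2r}]$. It is constant on $2^LJ_3/I$ for each component $I\neq\{1\}$ of $\Sigma$. The unspecified constants do not depend on $\varepsilon$ and are fixed in Section 3.7.

Let $\mathcal U$ be the open ball of radius $\varepsilon^5/2$ about $K_*+\frac12\varepsilon^5K_{\gamma,p}$. Its elements have the form
$$K=K_*+R,\qquad 0<R\le\varepsilon^5K_{\gamma,p}.$$
The $P_j$ of Theorem 2.1 are the production terms. Until Section 3.7 we use only upper bounds on them, so the modified kernels are covered too. Put $K_\sharp=K_*-\sum P_j$.

The mechanism is the following. Doubling carries almost all the flux along peaks at sizes near $2^n$. Production creates a few *messengers* of size near $2^ns_j$. Two transfers, each a collision with a much larger peak cluster, turn a messenger into a *relay* and then into a *collector*. The collector captures messengers of the target type until it has grown across a dilate of $A_e$. Removal returns misplaced clusters to the peaks.

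### 3.2 Geometry of the collisions

The *phase* of $x$ is the point of $2^{\mathbb Z}x$ in $[1,2)$. Let $d_I(x)$ be the distance from $\log x$ to $\log(2^{\mathbb Z}I)$, and let $d=d_{\{1\}}$. Define
$$H=\min_{j,e}\Big\{1.7,\ \frac dr,\ 0.9+\frac{d_{A_e}}r,\ 0.92+\frac{d_{\{\zeta_e\}}}r,\ 0.94+\frac{d_{\{\beta_j\}}}r\Big\},\qquad w=\varepsilon^{-H}.$$
We will show that sizes near $x$ have relative concentration $O(\varepsilon^{H(x)})$. Call $x$ *central* if $H(x)<0.9$, that is, if $d(x)<0.9r$. Call it *stray* if $H(x)=1.7$.

In a collision, $x$ denotes the larger partner and $y$ the smaller. All collisions of $K_*$ have $x/y\le2^L$. Captures and removals have $y/x\le r/100$.

**Lemma 3.1.**

*(a) In a transfer, capture or removal, some partner has $d\ge r$.*

*(b) Suppose both partners of a capture for the edge $e$ have $d_\Sigma\le4r$. Then, for some $k$, we have $y\in2^k\beta_jJ_4$ and $x\in2^{k+L}[1+0.95\alpha_e,1+(\Gamma+2.5)\alpha_e]$.*

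*(c) In a transfer with $y$ central, $x$ and $x+y$ are stray and lie in the same dyadic interval. In a first transfer with $x$ central, $d_{\{\beta_i\}}(y)\le4r$ and $d_{\{\zeta_e\}}(x+y)\le d(x)+r/100$. The same holds for a second transfer, with $\{\zeta_e\},A_e$ in place of $\{\beta_i\},\{\zeta_e\}$.*

*(d) In a removal with $y$ central, the phase of $x$ lies in $[1.3,2\mathrm e^{-r}]$.*

*Proof.* Parts (a) and (d) are read off from the supports.

For (b), let $s,s'\in\Sigma$ be close to the phases of $x,y$. Then $s/s'$ is close to $1/\beta_j$. As $L\to\infty$, all points of $\Sigma$ except the $\beta_i$ tend to 1. No product $\beta_i\beta_j$ equals 1 or a $\beta_{i'}$. Hence $s'=\beta_j$, and $s$ lies within $O(r)$ of $[1+0.8\alpha_e,1+(\Gamma+2)\alpha_e]$. This forces $s\in A_e$.

For (c), if $y$ is central then the phase of $x$ is within $O(r)$ of $2/\beta_i$ or $2/\zeta_e$. The relative increment, $O(\alpha_e')$ or $O(\alpha_e)$ respectively, is much smaller than the distance of that phase from 2. If $x$ is central, write $x+y=x(1+y/x)$ and use the support condition on $y/x$. ∎

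Put $\tilde H=\max\{H,\frac12\mathbf 1_{d\ge r/100}\}$. Let $\iota=1$ for productions, $\iota=-1.01$ for captures, and $\iota=0$ otherwise. Each summand of $W$ is then $O(\varepsilon^\iota)$.

**Lemma 3.2.** *Every collision of $K_*$ satisfies at least one of the following:*

*(A) $H(x+y)\le1/4$;*

*(B) $x$ and $x+y$ lie in the same dyadic interval, and $H(x+y)\le H(x)$;*

*(C) $H(x+y)\le\iota+\tilde H(x)+\tilde H(y)-0.01$.*

*Proof.* Except for captures, (C) holds whenever neither partner is central.

*Doubling with a central partner.* Both partners are near the same power of two, where $H=\min\{1.7,d/r\}$. Thus $H(x+y)\le\max\{H(x),H(y)\}$, which gives (C) if both have $d\ge r/100$. Otherwise one has $d<r/100$, the other has $d=ur$ with $u\le3.01$, and $H(x+y)\le u/2+0.01$. This gives (A) if $u\le0.48$, and (C) if $u>0.48$.

*Production.* If $H(x)+H(y)\ge0.75$, then (C) holds. Otherwise both partners are central and $d_{\{\beta_j\}}(x+y)\le\max\{d(x),d(y)\}$. Then $H(x+y)\le0.94+H(x)+H(y)$, and (C) holds again.

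*Transfer.* By Lemma 3.1(c), we have (B) if $y$ is central and (C) if $x$ is central.

*Capture and removal.* Here $H(x+y)\le H(x)+0.01$. If $[x,x+y]$ contains a power of two, (A) holds. If it does not and (B) fails, then $H$ increases somewhere on this interval. So the phase of $x$ lies in $[1,1.04]$, within logarithmic distance $2r$ of the right endpoint of a component of $\Sigma$. In a capture $y$ is then stray, by Lemma 3.1(b). In a removal $y$ is not central, by Lemma 3.1(d). Either way (C) holds. ∎

### 3.3 Moving frames and moment bounds

From now on $f$ is either a solution with $f(0)=0$, or a stationary solution with $\gamma>1$. The perturbation $R$ displaces each peak slightly, and these displacements accumulate over infinitely many scales. We therefore follow each peak in its own frame.

A *frame* is a pair of positive locally Lipschitz functions $(\ell(t),\rho(t))$. In a frame we set
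$$g=\rho^{-1}\sum_kf_k\delta_{k/\ell},\qquad\langle\varphi\rangle=\int\varphi\,dg,\qquad ds=\rho\ell^\gamma dt.$$
A prime denotes $d/ds$, and $\hat\ell=\ell'/\ell$, $\hat\rho=\rho'/\rho$. Equation (1.1) becomes

$$\langle\varphi\rangle'=\frac12\iint K\Delta\varphi\,dg\,dg-\hat\rho\langle\varphi\rangle-\hat\ell\langle x\partial_x\varphi\rangle+\rho^{-2}\ell^{-\gamma}\varphi(1/\ell). \tag{3.1}$$

The *ideal* frame of level $n$ is $(2^n,2^{-(1+a)n})$. The frame of level 0 will always be ideal. If $\gamma\le1$, it is the only frame we use.

Fix a smooth even cutoff $0\le\chi\le1$, equal to 1 on $[-2r,2r]$ and supported in $[-2.2r,2.2r]$. With $o_k=\log(2^{-k}x)$, define
$$(u_k,m_k,v_k)=2^{(1+a)k}\big\langle\chi(o_k)\,(1,o_k,o_k^2)\big\rangle .$$
A frame is *regular* if

$$\begin{gathered}|\hat\rho|\le\delta,\quad|\hat\ell|\le\delta\kappa,\quad|u_0-1|\le\delta^{3/2},\quad|m_0|\le\delta^{3/2}\kappa,\quad v_0\le\kappa^2,\\ \int_{[1/3,1]}w\,dg\le5,\qquad\int_{(0,1]}x^{1-p}dg\le1/\varepsilon.\end{gathered} \tag{3.2}$$

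Regular frames of levels $0,\dots,n$ form a *chain* if consecutive ones satisfy
$$|\log(\ell_{k+1}/2\ell_k)|\le\delta\kappa,\qquad|\log(2^{1+a}\rho_{k+1}/\rho_k)|\le\delta.$$
A dilation by $1+O(\kappa)$ changes $w$ by a factor $1+o(1)$. Hence, in the last frame of a chain,

$$\int_{[2^{-3L},1]}\big(w+\kappa^{-2}d^2\big)dg\le C,\qquad u_k=1+O(\delta)\quad(-\min\{n,L\}\le k\le0). \tag{3.3}$$

We often divide the sizes into *cells* $[\mathrm e^{lr},\mathrm e^{(l+1)r})$, with left endpoint $x_l$ and measure $g_l$. Any two sizes in one cell interact by doubling.

**Lemma 3.3.**

*(a) Fix $b$ with $\max\{0,1-\gamma\}<b<2(1-\gamma-p)$. Then $\sum_{k\le Y}kf_k\le CY^{b/2}$ for all $Y\ge1$. In particular $\sum k^{\gamma+p}f_k\le C$. The same holds for the truncated equilibria of Section 2.3.*

*(b) Let $\gamma>1$. In the last frame of a chain defined for $s\ge0$, we have $\int_{[1,\infty)}x\,dg\le C$ for $s\ge1$.*

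*Proof.* (a) In the frame of level 0, take $\varphi=x(2-(x/Y)^b)\mathbf 1_{x\le Y}$. Then $\Delta\varphi\le0$, and $\Delta\varphi\le-cY^{-b}x^{1+b}$ for $x,y\le Y$ in one cell. Counting only sizes up to $Y$, the Cauchy–Schwarz inequality gives
$$\langle\varphi\rangle'\le2-cY^{-b}\sum_lx_l^{\gamma-1+b}(x_lg_l)^2\le2-cY^{-b}\langle\varphi\rangle^2,$$
and the bound follows.

(b) Put $x_*=2^{-L-1}$. Let $\varphi=x+x^{1-a}$ for $x\ge x_*$, let $\varphi=0$ for $x\le x_*/2$, and interpolate linearly. Truncate $\varphi$ at a large size that is fixed in the original variables.

Collisions with $y\ge x_*$ have $\Delta\varphi\le0$. Those within cells contribute at most $-c\sum x_l^a(x_lg_l)^2$.

Collisions of $K_*$ with $y<x_*$ matter only if both partners lie in $[2^{-3L},1]$. They contribute at most $C$, by (3.3). This includes captures: by Lemma 3.1(b), either one partner is stray or neither is central, so their rate is $O(\varepsilon^{0.69})$.

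The remaining part of $R$, the frame terms and the source contribute at most $C(1+\langle\varphi\rangle)$. Thus $\langle\varphi\rangle'\le C-c\langle\varphi\rangle^2$, uniformly in the truncation. ∎

Since $R\le C\varepsilon^5y^{-p}x^{\gamma+p}$, these bounds have the following consequence. For Lipschitz $\varphi$ supported in $[1/2,2^{7L}]$, the contribution of $R$ to (3.1) is $O(\varepsilon^4\operatorname{Lip}\varphi)$. All such test functions below have $\operatorname{Lip}\varphi\le\varepsilon^{-2}$, so this term is always negligible. They also vanish at the monomer size.

### 3.4 The initial stage and the small sizes

For $E\subset\{2,\dots,Y\}$, let $Q_E=\sum_{k\in E}f_k/k$. Let $D_E$ be the rate of collisions with a partner in $E$. Let $I_E$ be the rate of collisions whose product is in $E$ and whose partners are not. Then

$$\dot Q_E\le I_E-D_E/(2Y^2). \tag{3.4}$$

Put $t_0=\lambda^{-1/2}$. Let $n_0=\lceil t_0\rceil$ if $\gamma>1$, and $n_0=0$ otherwise. Note that $C^{n_0}=\varepsilon^{-o(1)}$.

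**Lemma 3.4.** *Let $f(0)=0$, $n\le n_0$ and $t\in[t_0-1,t_0]$. In the ideal frame of level $n$, we have $|u_k-1|\le\delta^2$ for $-n\le k\le6L$. Moreover, on $(0,2^{7L}]$,*
$$g\{d>0\}\le C^{n+1}\sqrt\lambda\,\varepsilon,\qquad g\{H>0.99\}\le\varepsilon^{1.9}.$$
*In particular, the ideal frames of levels $0,\dots,n_0$ form a chain on this time interval.*

*Proof.* Take $Y=2^{n+8L}$, and let $E$ consist of the sizes up to $Y$ that are not powers of two. Only production and $R$ contribute to $I_E$, so $I_E\le Y^C\lambda\varepsilon$. By (3.4), both $Q_E$ and $\int_0^{t_0}D_E$ are at most $Y^C\sqrt\lambda\,\varepsilon$.

Next let $E'=\{k\le Y:H(k)>0.99\}$. Consider collisions whose partners lie outside $E'$.

- A capture does not increase $H$, by Lemma 3.1(b).
- A doubling with a power of two, or a production by two powers of two, has its product outside $E'$.
- In a transfer or removal involving a power of two, that power must be the larger partner, since otherwise the larger one is stray. The product then has $H\le0.93$.

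All other such collisions with product at most $Y$ have total rate at most $Y^C\varepsilon^2$. So (3.4) gives the second bound.

Finally, compare with the solution of
$$\dot{\bar u}_k=2^{ak}(\bar u_{k-1}^2-\bar u_k^2),\qquad\bar u_{-1}=1,\qquad\bar u_k(0)=0.$$
In the variables $2^{-(1+a)k}\bar u_k$ this system is an $\ell^1$ contraction, since each gain term is half the preceding loss term. For $2^{k+L}\le Y$, the $f_{2^k}$ satisfy the same equations with a total integrated error at most $Y^C\varepsilon$.

By induction, $\bar u_k$ increases with $t$ and decreases with $k$. So $Z_k=\sum_{l=0}^k2^{-al}(1-\bar u_l)$ satisfies $\dot Z_k=-(1-\bar u_k^2)\le-cZ_k$. Hence $1-\bar u_k(t)\le Z_k(t-1)\le C\mathrm e^{-ct}$, uniformly in $k$ if $a>0$. For $t\ge t_0-1$ this is $o(\delta^2)$. ∎

Each bound in the rest of the proof comes from a differential inequality. The bound is reached after the stated time and is preserved once it holds. For a stationary solution in a constant frame it therefore holds outright.

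**Lemma 3.5.** *For $t\ge t_0$ the frame of level 0 is regular. Moreover, the sizes below $2^{L-1}$ with phase larger than $1.3$ have total concentration at most $C\varepsilon^{1.9}$.*

*Proof.* Take $E$ as in the last proof, with $Y=2^{3L}$. Collisions between equal sizes give $D_E\ge cQ_E^2$, so $Q_E\le C\sqrt\varepsilon$ at all times. For $0\le k\le2L$, the numbers $U_k=2^{(1+a)k}f_{2^k}$ satisfy
$$\dot U_k=2^{ak}(U_{k-1}^2-U_k^2)+O(D_E+\varepsilon),\qquad U_{-1}=1.$$
For a large $C_1$, the function $\Phi_k=|U_k-1|+C_1Q_E$ therefore obeys
$$\dot\Phi_k\le-c\Phi_k+C|U_{k-1}-1|+C\sqrt\varepsilon.$$
By Lemma 3.4 and induction, $U_k=1+O(\delta^2)$ for $t\ge t_0$. This proves regularity.

For $0\le l\le7$, let $E_l$ be the set of sizes below $2^{L-1}$ with phase larger than $\beta_1^l$. Note that $\beta_1^7<1.3$. Let $N_l$ be the total concentration in $E_l\setminus E_7$.

Doublings, captures and removals do not contribute to $I_{E_{l+1}}$. A production that contributes has a partner in $E_l\setminus E_7$. A transfer that contributes has $x\in E_l\setminus E_7$, and $y$ is not a power of two, since otherwise $x\in E_7$. Thus
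$$I_{E_0}\le C\varepsilon,\qquad I_{E_{l+1}}\le C\sqrt\varepsilon N_l+C\varepsilon^5.$$

Put $\Theta=\sum_l\varepsilon^{0.4(7-l)}Q_{E_l}$. At all times $\dot\Theta\le C\varepsilon^{3.8}+C\varepsilon^{0.1}\Theta$, which controls $\Theta$ on $[0,t_0]$. For $t\ge t_0$, each cluster in $E_0\setminus E_7$ undergoes doubling or removal with a peak at rate at least $c\lambda$. So $N_l\le CD_{E_l}/\lambda$, and $\dot\Theta\le C\varepsilon^{3.8}-c\Theta^2$. Hence $Q_{E_7}\le\Theta\le C\varepsilon^{1.9}$. ∎

### 3.5 Formation of peaks above a regular frame

**Proposition 3.6.** *In the last frame of a chain defined for $s\ge0$, and for $t\ge t_0$, the following hold for $s\ge\lambda^{-3}$:*

$$u_k=1+O(\sqrt\delta)\ \ (0\le k\le4L),\qquad\int_{[1/2,2^{3L}]}d^2\,dg\le\varepsilon^{0.6},\qquad\int_{[1/2,2^{3L}]}(w-1)\,dg=o(1). \tag{3.5}$$

*If $n\le n_0$ and the chain is ideal on $[t_0-1,t_0]$, they hold for all $t\ge t_0$.*

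*Proof.* We first wait until the bounds of Lemma 3.3 hold.

*Step 1: a first bound on the spread.* For $Z\in\{3L,6L\}$, let $\psi=\min\{d,r\}^2/x$ on $[1,2^Z]$ and $\psi=0$ elsewhere. Put $Q=\langle\psi\rangle$, and let $D=\iint K_\sharp(x,y)\psi(x)\,dg\,dg$ be taken over all ordered pairs.

Every collision of $K_\sharp$ has a partner $z$ with $\min\{d(z),r\}\ge\min\{d(x+y),r\}$. For doubling this follows from convexity, and otherwise from Lemma 3.1(a). If such a $z$ can be chosen with $z\ge1$, then $\psi(x+y)\le(1-c)\psi(z)$.

The other collisions have total gain at most $C\kappa^2$. For the bounded summands of $W$ this follows from (3.3). For a capture with nonzero gain we must have $d(x)<r$ and $y<1$. Then $y$ is stray by Lemma 3.1(b), and the rate is $O(\varepsilon^{0.69})$.

Since $|x\partial_x\psi|\le C\sqrt\psi$, we obtain

$$Q'\le-cD+C\delta Q+C\kappa^2. \tag{3.6}$$

Collisions within cells give $D\ge cQ^2$. So $Q\le C\delta$ after time $1/\delta$.

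*Step 2: the heights of the peaks.* Take $Z=6L$. For $1\le k\le4L$,
$$u_k'=2^{ak}(u_{k-1}^2-u_k^2)+O(\sqrt\delta+D).$$
The main term comes from doublings whose partners both have $d<r$. Any other collision of $K_\sharp$ has a partner with $d\ge r$. If such a partner is at least 1, the collision is counted in $D$. Otherwise it is estimated as in Step 1.

By (3.6) and induction on $k$, the function $\Phi=|u_k-1|+C_1Q$ satisfies $\Phi'\le-c\Phi+C\sqrt\delta$ for a large $C_1$. This proves the first claim.

*Step 3: a lower bound on the collision rate.* Consider a cluster of size in $[2^k,2^{k+1}]$, with $-1\le k<3L$.

- If $d\le2.7r$, it doubles with the nearest peak.
- Otherwise, if its phase is at most $1.4$, it is the smaller partner in removals with the peak at $2^{k+L}$.
- In the remaining case, it is the larger partner in removals with the peak at $2^{k+1-L}$.

The last of these peaks is missing only for sizes covered by Lemma 3.5. So every such cluster has collision rate at least $c\lambda$ under $K_\sharp$, except on a set of $g$-measure $O(\varepsilon^{1.9})$.

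For $Z=3L$, inequality (3.6) now gives $Q'\le-c\lambda Q+C\kappa^2$. This proves the second claim after time $C\lambda^{-2}$.

*Step 4: the weighted bound.* Let $h=(w-\varepsilon^{-1/4})^+$. Then
$$w-1\le h+\varepsilon^{-1/4}d/(\lambda r),$$
and the last term has integral $o(1)$ by Step 3.

We estimate $X=\langle\varphi\rangle$, where $\varphi=x^{-1}h\,\mathbf 1_{[2^k,2^{k+1}]}$, by induction on $k=-1,\dots,3L-1$. By (3.3), Step 3 and the induction hypothesis, the integral of $\varepsilon^{-\tilde H}$ is at most $C$ over $[2^{-3L},2^k]$. Over $[2^{-3L},2^{k+1}]$ it is at most $C(1+X)$.

In cases (A) and (B) of Lemma 3.2, we have $\varphi(x+y)\le(1-c)\varphi(x)$. In case (C), a nonzero gain requires $y\le2^k$, so the total gain is at most $C\varepsilon^{0.01}(1+X)$. Also $|x\partial_x\varphi|\le Cw/\lambda$. With the collision rate from Step 3, we get
$$X'\le-c\lambda X+C\delta X+C\varepsilon^{0.01}(1+X).$$
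Initially $X\le C\varepsilon^{-1.7}$, so $X\le\varepsilon^{0.005}$ after time $C\lambda^{-2}$. This proves (3.5).

Under the last hypothesis of the proposition, Lemmas 3.3 and 3.4 show that all the bounds above already hold at $t_0$. No waiting is then needed. ∎

### 3.6 Propagation to all sizes

**Proposition 3.7.** *Let $\gamma>1$. There are frames of all levels that form a chain and satisfy (3.5). They are available for $t\ge t_0$ if $n\le n_0$, and for $t\ge t_0+1$ in general. If $f(0)=0$ and $n\le n_0$, the frame is ideal at $t_0$. For stationary solutions the frames are constant and depend continuously on $f$.*

*Proof.* Work in the last frame of a chain, once (3.5) holds. Apply (3.1) to $u_1,m_1,v_1$. All relevant collisions other than doublings of two central clusters have total rate $O(\varepsilon^{0.69})=o(\kappa^2)$. The derivative of $\chi$ is supported on stray sizes.

Two clusters with logarithmic offsets $o,o'$ produce one with offset $\frac12(o+o')+O((o-o')^2)$. Hence, with an absolute constant $C_0$,

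$$\begin{aligned}u_1'&=2^a(u_0^2-u_1^2)-\hat\rho u_1+O(\varepsilon^{0.3}),\\ m_1'&=2^a(u_0m_0-u_1m_1)-\hat\rho m_1-\hat\ell u_1+O(\varepsilon^{0.6}),\\ v_1'&\le2^a\Big[\tfrac{1+C_0r}2(u_0v_0+m_0^2)-(1-C_0r)u_1v_1\Big]-\hat\rho v_1-2\hat\ell m_1+o(\kappa^2).\end{aligned}$$

After time $C/\lambda$ these give, in turn, $u_1=1+O(\delta)$, $m_1=O(\delta\kappa)$ and $v_1\le0.6\kappa^2$.

The first two equations then take the common form $y_1'=\mu(y_0-y_1)-q+O(\delta^2)$, where
$$(y_k,q,\mu)=(u_k-1,\ \hat\rho,\ 2^{1+a})\qquad\text{or}\qquad(y_k,q,\mu)=(m_k/\kappa,\ \hat\ell/\kappa,\ 2^a).$$
Let $\theta_u,\theta_m$ be the corresponding solutions of $\theta'=\mu(y_0-\theta)-q$ with initial value 0. In the stationary case take $\theta=y_0$ instead. Since $|q|\le\delta$, $|y_0|\le\delta^{3/2}$ and $\mu>1$,
$$|\theta|\le\delta/\mu+\delta^{3/2}\le\delta,\qquad|\theta'+q|\le\delta+C\delta^{3/2}.$$
After a further time $C/\lambda$ we also have $|y_1-\theta|\le C\delta^2$.

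Define the next frame by
$$\ell_+=2\ell\,\mathrm e^{\kappa\theta_m},\qquad\rho_+=2^{-1-a}\rho\,\mathrm e^{\theta_u}.$$
We check (3.2) for it.

- Its time runs faster by the factor $2^a\mathrm e^{O(\delta)}$. Since $a>0$, this restores $|\hat\rho_+|\le\delta$ and $|\hat\ell_+|\le\delta\kappa$.
- In this frame $u_0=1+O(\delta^2)$, $m_0=O(\delta^2\kappa)$ and $v_0\le\kappa^2$.
- By (3.5), the integral of $w$ over $[1/3,1]$ is $1+2^{1+a}+o(1)$. This is less than 5 because $\gamma<2$.
- The last integral in (3.2) is at most $2^{a+p}\mathrm e^{O(\delta)}(\varepsilon^{-1}+C)\le\varepsilon^{-1}$, because $a+p<0$ by locality.

So the chain extends by one level after time at most $2\lambda^{-3}$ in the variable $s$. For $n<n_0$, Lemma 3.4 shows that no waiting is needed, and the new frame continues the ideal one. The remaining waiting times, measured in $t$, add up to at most $C\lambda^{-3}2^{-an_0/2}=o(1)$. ∎

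### 3.7 Derivation of the network equations

Work in the frame of level $n\in\mathcal N$, with the time $d\tau=\lambda\,ds=\omega_n\,dt$. In this section the constants in $O(\cdot)$ do not depend on $\Gamma$ or $L$.

For a set $I$, put $\chi_I(x)=\chi(\operatorname{dist}(\log x,\log I))$. For an edge with data $(i,j,\nu)$, put $X_e=2^{k_j+L}$ and $\Lambda_e=\alpha_eX_e/s_j$. Define

$$b_{j,\nu}=\frac{2^{(1+a)\nu}}\varepsilon\Big\langle\frac{x}{2^\nu s_j}\chi_{\{2^\nu s_j\}}\Big\rangle,\qquad y_e=\frac{\Lambda_e}\varepsilon\langle\chi_{\{\alpha_eX_e\zeta_e\}}\rangle,\qquad N_e=\frac{\Lambda_e}\varepsilon\langle\chi_{X_eA_e}\rangle,$$

$$q_e=\frac1\varepsilon\Big\langle\frac{X_e(1+(\Gamma+4)\alpha_e)-x}{s_j}\,\chi_{X_eA_e}\Big\rangle .$$

The first three count messengers, relays and collectors. The last measures how many more messengers the collectors can absorb. Write $b_j=b_{j,0}$.

By (3.3) and (3.5), the following collisions have total rate at most $C\varepsilon^{1.5}=o(\lambda\varepsilon)$ in the relevant range of sizes:

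- doublings, transfers and removals with a stray partner or with no central partner;
- productions with a non-central partner;
- captures with one stray partner and no central partner.

A capture with a central partner does not affect our four quantities, by Lemma 3.1(b).

By Lemma 3.1, the only remaining collisions that affect them are the intended ones. These are production by two peaks, transfer or removal by a larger peak, and capture of a messenger by a collector. Let $\mathcal E_e\ge0$ be the rate at which the last kind decreases $b_j$. It decreases $q_e$ at exactly the same rate, because mass is conserved in a collision.

The heights of the peaks are $1+o(1)$, and the frame terms are negligible since $\delta=o(\lambda)$. We can therefore fix the constants of Section 3.1 so that

$$\begin{aligned}\partial_\tau b_j&=\mu_jS_j-\mu_jb_j-\sum_{j(e)=j}\mathcal E_e,&\qquad\partial_\tau y_e&=\frac{\mu_jG_e}\Gamma b_{i,\nu}-(\Gamma+\mu_j)y_e,\\ \partial_\tau N_e&=\Gamma y_e-\mu_jN_e,&\partial_\tau q_e&=\Gamma^2y_e-\mu_jq_e-\mathcal E_e.\end{aligned} \tag{3.7}$$

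Here each term other than $\mathcal E_e$ is correct up to a factor $1+O(1/\Gamma)$, and there is an additive error $o(1)$.

Indeed, the production height sets $\mu_jS_j$, and the two transfer heights set $\mu_jG_e/\Gamma$ and $\Gamma$. The removal heights set the decay rates $\mu_j$. This is possible for the messengers because their loss rate through transfers is $O(1/\Gamma)$. Finally, a new collector enters $q_e$ with weight $\Lambda_e(\Gamma+O(1))$.

The $b_{i,\pm1}$ obey the first equation with its right side multiplied by $2^{\pm a}$, except that $b_{i,-1}=0$ when $n=0$. Dropping the $\mathcal E_e$ leaves a stable triangular system of linear inequalities. Suppose the non-central clusters in $[1/2,2^{3L}]$ initially have measure at most $\Xi\varepsilon$. Then, after time $C\log(1+\Xi)$ in the variable $\tau$,

$$b_{j,\nu}\le\tfrac32S_j,\qquad y_e=O(\Gamma^{-2}),\qquad N_e=O(\Gamma^{-1}),\qquad q_e\le2G_eS_{i(e)}. \tag{3.8}$$

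For $n\le n_0$ we start at $t_0$, with $\Xi=C^{n+1}\sqrt\lambda$ by Lemma 3.4. For $n>n_0$ we start at $t_0+1$, with $\Xi=1/\varepsilon$. Since $\omega_n\ge\lambda2^{an/2}$, the bounds (3.8) hold for all $n\in\mathcal N$ from a common time $t=o(1/\lambda)$ on.

Put $\bar q_j=\sum_{j(e)=j}q_e$. Collectors beyond $X_e(1+\Gamma\alpha_e)$ contribute at most $4N_e$ to $q_e$. All other non-stray collectors capture non-stray messengers at the full rate. Hence there is $C_2=O(1)$ such that
$$\min\{b_j,\bar q_j\}\ge C_2/\Gamma\quad\Longrightarrow\quad\sum_{j(e)=j}\mathcal E_e\ge c\,\varepsilon^{-0.01}.$$
In that case both $b_j$ and $\bar q_j$ decrease at a rate that tends to infinity as $\varepsilon\to0$. So $\min\{b_j,\bar q_j\}\le C_2/\Gamma$ from a time $t_*=o(1/\lambda)$ on.

Now define
$$z_{n,j}=b_j-\sum_{j(e)=j}(q_e+\Gamma y_e).$$
Then $z_{n,j}^+=b_j+O(1/\Gamma)$. In (3.7) the terms $\mathcal E_e$ cancel exactly, and the terms $\Gamma^2y_e$ cancel up to $O(1/\Gamma)$. Therefore
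$$\partial_\tau z_{n,j}=\mu_j\Big(S_j-\sum_{j(e)=j}G_eb_{i(e),\nu(e)}-z_{n,j}\Big)+O(1/\Gamma).$$

Up to $o(1)$, the quantity $b_{i,\nu}$ in the frame of level $n$ equals $b_i$ in the frame of level $n+\nu$. With (3.8), this proves (2.1) for large $\Gamma$. At level 0, all four quantities are $o(1)$ at $t_0$ and grow by $o(1)$ up to $t_*$, so $z_0(t_*)=o(1)$.

Property (a) of Theorem 1.1 follows from the definition of a chain. Property (b) holds because $b_j$ differs from the stated sum by $O(r)+o(1)$. This proves part (i) of Theorem 2.1.

For a stationary solution, all of the above holds with constant frames. Modifying $P_j$ only multiplies the production term by a factor $\vartheta_{n,j}$ with the stated properties. The $z_n$ depend continuously on $f$ by construction. Finally, in every frame $g([1.2,1.8])\le C\varepsilon^{1.7}$, while $g([0.9,1.1])\ge1/2$. This excludes $f_k\sim Ak^{-(\gamma+3)/2}$ with $0<A<\infty$, and proves part (ii). ∎
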